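# Weighted estimates for the $\bar\partial$-equation on $\mathbb C$-convex domains, with and without finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a lineally convex domain of finite type, we give a necessary and sufficient geometric condition for solving the $\bar\partial$-equation from $L^p(\delta^\gamma)$ to $L^q(\delta^{\gamma'})$, to $BMO$, or to a Lipschitz space. For $(0,1)$-forms, $1\le p\le q\le2$ and $\gamma,\gamma'\ge0$, the same criterion holds on every bounded $\mathbb C$-convex domain, with no assumption of smoothness or type. For large exponents the type assumption cannot be dropped: if $n\ge3$, the $L^p$ estimates with $4(n-1)/(n-2)<p\le\infty$ fail on a smoothly bounded convex domain of $\mathbb C^n$.

## 1. Introduction

On convex domains of finite type, Hölder and $L^p$ estimates for $\bar\partial$ are due to Diederich, Fischer and Fornæss [DFF], Cumenge [Cu] and Fischer [Fi]. Hefer [He] refined them using the multitype, and Yao [Y] extended them to Sobolev spaces. For lineally convex domains of finite type, Charpentier, Dupain and Mounkaila [CDM, Theorem 2.1] proved weighted estimates with a gain on both the exponent and the weight. Charpentier and Dupain improved these in [CD1] and [CD2]. The exponents in all these results depend only on the dimension, the degree and a type. They are attained on some ellipsoids [CKM], but not on every domain.

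Much less is known without finite type. Polking [Po] proved $L^p$ estimates, $1<p<\infty$, on smooth convex domains of $\mathbb C^2$. In higher dimension, Jouenne [J] obtained them under an additional weighted hypothesis on the tangential part of the data. The question for smooth convex domains of $\mathbb C^n$ is Problem 6.3.2 of [BFGK]. Pseudoconvex counterexamples were given by Sibony [Si], Berndtsson [Be], Fornæss and Sibony [FS] and, recently and in finite type, Du [Du]. We know of no earlier convex one.

In this paper we determine the exact range of the weighted estimates on each lineally convex domain of finite type. We then remove both smoothness and finite type for $(0,1)$-forms and exponents at most $2$. Finally we show that the problem of [BFGK] has a negative answer for large $p$.

As in [CDM], we use a Berndtsson–Andersson kernel [BA] and a Schur test. The weight of the kernel is new. It is built from $n$ complex hyperplanes for each Whitney cell and is globally holomorphic, so neither the Diederich–Fornæss support function nor the $\bar\partial$-Neumann operator is needed.

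## 2. Notations and main results

We use the following notations.

- $\Omega\subset\mathbb C^n$, $n\ge2$, is a bounded $\mathbb C$-convex domain: its nonempty intersections with complex lines are connected and simply connected. Bounded convex domains and smoothly bounded lineally convex domains are of this kind [APS, Chapter 2].
- $\delta$ is the distance to $\partial\Omega$, and $L^p(\delta^\gamma)$ is the $L^p$ space of the measure $\delta^\gamma dz$, where $dz$ is Lebesgue measure. Forms carry the Euclidean norm. Their degree is $(0,r)$ with $1\le r\le n-1$.
- $\Lambda_\alpha$, $0<\alpha<1$, is the Lipschitz space. $\Lambda_0$ stands for $BMO(\Omega)$, defined with the Euclidean balls contained in $\Omega$.
- $R_k(z)$ is the largest radius of a $k$-dimensional complex affine ball centered at $z$ and contained in $\Omega$. Thus $R_1\ge\dots\ge R_n=\delta$. We put
$$V_r=R_r^{2r}\prod_{j>r}R_j^2 .$$
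- If $\Omega$ is smooth and of finite type $m$, then $m_r$ is the maximal order of contact of $\partial\Omega$ with $r$-dimensional complex affine subspaces. Thus $2\le m_r\le m$.

We say that $\bar\partial$ is *solvable from $X$ to $Y$* if every $\bar\partial$-closed $(0,r)$-form $f$ with coefficients in $X$ equals $\bar\partial u$ for some $u$ with coefficients in $Y$. By the open mapping theorem, $u$ can then be chosen with $\|u\|_Y\le C\|f\|_X$.

**Theorem 2.1.** *Let $\Omega$ be a smoothly bounded lineally convex domain of finite type, and let $\gamma,\gamma'>-1$.*

1. *Let $1\le p\le q<\infty$ and $\theta=\frac1p-\frac1q<\frac1{2n}$. Then $\bar\partial$ is solvable from $L^p(\delta^\gamma)$ to $L^q(\delta^{\gamma'})$ if and only if*
$$\sup_\Omega\ R_r\,V_r^{-\theta}\,\delta^{\gamma'/q-\gamma/p}<\infty. \tag{2.1}$$
2. *Let $2n<p\le\infty$ and $0\le\alpha<1-\frac{2n}p$. Then $\bar\partial$ is solvable from $L^p(\delta^\gamma)$ to $\Lambda_\alpha$ if and only if*
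$$\sup_\Omega\ R_r\,V_r^{-1/p}\,\delta^{-\alpha-\gamma/p}<\infty. \tag{2.2}$$

*In both cases the solution is given by a bounded linear integral operator.*

The bounds $\frac1{2n}$ and $1-\frac{2n}p$ are those of interior elliptic regularity. The known exponents follow from the theorem.

**Corollary.** *Let $\Omega$ be as in Theorem 2.1, $-1<\gamma'\le\gamma$ and $\nu=m_r(n-r+1)+2r$. Then $\bar\partial$ is solvable from $L^p(\delta^\gamma)$*

1. *to $L^q(\delta^{\gamma'})$, if $1\le p\le q<\infty$ and $\displaystyle\frac1p-\frac1q\le\frac{1-m_r(\gamma-\gamma')/p}{\nu+m_r\gamma'}$;*
2. *to $\Lambda_\alpha$ with $\displaystyle\alpha=\frac1{m_r}\Big(1-\frac{\nu+m_r\gamma}p\Big)$, if $p\ge\nu+m_r\gamma$.*

This contains Theorem 2.1 of each of [CDM], [CD1] and [CD2]. It replaces $m$ by $m_r$, and it includes the endpoint $p=1$, $\gamma\ge0$, which is excluded in [CD2].

Theorem 2.1 is stronger than the corollary. Take $\Omega=\{|z_1|^2+(|z_2|^2+\dots+|z_n|^2)^{m/2}<1\}$ with $m$ even. A direct computation gives $R_1\simeq R_{n-1}\lesssim\delta^{1/m}$, with equivalence on the $z_1$-axis. For $r=1$ and $\gamma=\gamma'=0$, condition (2.1) therefore reads $\theta\le1/(2m+2n-2)$. The results quoted above give only $\theta\le1/(mn+2)$.

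Our second result requires neither smoothness nor finite type.

**Theorem 2.2.** *Let $\Omega$ be any bounded $\mathbb C$-convex domain. Let $\gamma,\gamma'\ge0$, $1\le p\le q<\infty$ and $\theta=\frac1p-\frac1q<\frac1{2n}$. Assume that either*

1. *$p=1$, or*
2. *$r=1$ and $q\le2$.*

*Then $\bar\partial$ is solvable from $L^p(\delta^\gamma)$ to $L^q(\delta^{\gamma'})$ if and only if (2.1) holds.*

When $p=q$ and $\gamma=\gamma'$, condition (2.1) is automatic. In particular, **$L^p$ estimates for $(0,1)$-forms hold on every bounded convex domain of $\mathbb C^n$ for $1\le p\le2$.** Some upper bound on the exponents is unavoidable.

**Theorem 2.3.** *For $n\ge3$ there is a smoothly bounded convex domain $\Omega\subset\mathbb C^n$, strongly convex except at one boundary point, with the following properties.*

1. *If $\frac{4(n-1)}{n-2}<p<\infty$ and $\gamma>-1$, some $\bar\partial$-closed $(0,1)$-form in $L^p(\delta^\gamma)$ has no solution in $L^p(\delta^\gamma)$.*
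2. *Some $\bar\partial$-closed $(0,1)$-form, continuous on $\overline\Omega$, has no bounded solution.*

## 3. Proof of Theorem 2.1

Finite type is first used in Lemma 3.3. Before that, $\Omega$ is any bounded $\mathbb C$-convex domain.

### 3.1. Geometry and peak functions

We use two facts from [APS, Chapter 2]:

- every point outside $\Omega$ lies on a complex hyperplane disjoint from $\Omega$;
- the image of $\Omega$ under a nonconstant complex affine function is simply connected.

Let $\mathcal L$ be the set of complex affine functions without zeros in $\Omega$, and write $\ell'$ for the linear part of $\ell$. Put
$$|v|_z=\sup_{\ell\in\mathcal L}\frac{|\ell'(v)|}{|\ell(z)|},\qquad D(z,\zeta)=1+|z-\zeta|_\zeta .$$
By the first fact, $1/|v|_z$ is the largest $t$ such that $z+\lambda v\in\Omega$ for $|\lambda|<t$. This is the norm studied in [NPZ]; see also [Sa]. We have
$$\frac1{R_k(z)}=\min_{\dim E=k}\ \max_{v\in E,\,|v|=1}|v|_z .$$
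Since $\big|\,|\ell(z)|-|\ell(\zeta)|\,\big|\le|\ell(\zeta)|\,|z-\zeta|_\zeta$,
$$|v|_\zeta\le D(z,\zeta)|v|_z,\qquad \delta(z)\le D(z,\zeta)\delta(\zeta),\qquad |v|_z\le2|v|_\zeta\ \text{ if }|z-\zeta|_\zeta\le\tfrac12. \tag{3.1}$$

For $a\in\Omega$, choose $\ell_1,\dots,\ell_n$ in the compact set $\{\ell\in\mathcal L:\ell(a)=1\}$ so as to maximize $|\det(\ell_1',\dots,\ell_n')|$. Cramer's rule gives
$$\max_j|\ell_j'(v)|\le|v|_a\le\sum_j|\ell_j'(v)| .$$
Diagonalize the Hermitian norm $\|v\|_a=(\sum|\ell'_j(v)|^2)^{1/2}$. The min-max principle gives unitary coordinates, which we call *adapted at $a$*, in which $|v|_a\simeq\max_j|v_j|/R_j(a)$.

Let $E_a(t)=\{z:\|z-a\|_a<t/(12\sqrt n)\}$, so that $|z-a|_a<\frac14$ on $E_a(3)$. The norms vary slowly by (3.1). The Whitney construction therefore gives a countable set $\mathcal A\subset\Omega$ and a smooth partition of unity $(\chi_a)_{a\in\mathcal A}$ such that
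$$\operatorname{supp}\chi_a\subset E_a(1),\qquad |d\chi_a(v)|\lesssim|v|_a,$$
and such that the sets $E_a(3)$ have bounded overlap.

**Lemma 3.1.** *For each $a\in\Omega$ there are a holomorphic function $G_a$ on $\Omega$ and a linear form $Q_a(z,\zeta)$, holomorphic on $\Omega\times E_a(3)$, such that:*

1. *$G_a(a)=1$, $|G_a|\simeq1$ on $E_a(3)$, and $|G_a(z)|+\delta(a)|\nabla G_a(z)|\lesssim D(z,a)^{-1}$;*
2. *$1+Q_a(z,\zeta)(z-\zeta)=G_a(z)/G_a(\zeta)$, and $|Q_a(v)|+\delta(a)|\nabla_zQ_a(v)|\lesssim|v|_a$.*

*The constants depend only on $n$.*

*Proof.* The domain $U=\ell_j(\Omega)$ is simply connected, contains $1$ and omits $0$. Hence its complement contains a continuum $\Gamma\subset\{|w|\le\frac18\}$ joining $0$ to a point $b$ with $|b|=\frac18$. On the unbounded component of $\mathbb C\setminus\Gamma$, which contains $U$, the function $1-b/w$ has a logarithm vanishing at infinity. Write $(1-x)^{3/2}=\sum c_kx^k$ and set
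$$g(w)=w^3(1-b/w)^{3/2}-w^3\sum_{k\le3}c_k(b/w)^k .$$

For $|w|\ge\frac12$ we have $g(w)=w^3\sum_{k\ge4}c_k(b/w)^k$ with $0<c_k\le c_4$. So $|g|\simeq|w|^{-1}$ and $|g'|\lesssim|w|^{-2}$ there. For $|w|\le\frac12$, both $g$ and $g'$ are bounded, because the first term is a branch of $(w(w-b))^{3/2}$ and the second is a polynomial.

Put $g_j=g/g(1)$ and $G_a=\prod_jg_j\circ\ell_j$. Since $|\ell_j'|\le1/\delta(a)$ and $\prod_j(1+|\ell_j(z)|)\gtrsim D(z,a)$, we get (1). Now set
$$Q_a=\sum_j\Big(\prod_{i<j}\frac{g_i(\ell_i(z))}{g_i(\ell_i(\zeta))}\Big)\frac{g_j(\ell_j(z))-g_j(\ell_j(\zeta))}{g_j(\ell_j(\zeta))\,(\ell_j(z)-\ell_j(\zeta))}\ \ell_j' .$$
The identity in (2) is a telescoping sum. For $|w'-1|\le\frac14$, the quotient $(g_j(w)-g_j(w'))/(w-w')$ and its $w$-derivative are bounded on $U$. This follows from Cauchy's estimates when $|w-1|\le\frac13$, and is immediate otherwise. The bounds in (2) follow. ∎

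### 3.2. The solution operator

Put $Q=\sum_{a\in\mathcal A}\chi_a(\zeta)Q_a(z,\zeta)$, viewed as a $(1,0)$-form in $\zeta$. Put also $G=1+Q(z-\zeta)$ and $s=\sum(\bar\zeta_j-\bar z_j)d\zeta_j$. The kernel of [BA] associated with the weight function $\xi^{N+n}$ is
$$K=\sum_{k=1}^nC_{k,N}\,G^{N+k}\,\frac{s\wedge(\bar\partial s)^{k-1}\wedge(\bar\partial Q)^{n-k}}{|\zeta-z|^{2k}} .$$
Let $K^r$ be its component of bidegree $(0,r-1)$ in $z$, and let $Tf=\pm\int_\Omega f\wedge K^r$. For compactly supported $(0,r)$-forms, the Koppelman formula of [BA] reads
$$f=\bar\partial Tf+T\bar\partial f. \tag{3.2}$$
There is no projection term, because $Q$ is holomorphic in $z$ and $r\ge1$. For the same reason, only the terms with $k\ge r$ occur in $K^r$.

Write $D=D(z,\zeta)$ and $t=|z-\zeta|$. Lemma 3.1 gives $|G|+\delta(\zeta)|\nabla_zG|\lesssim D^{-1}$. In coordinates adapted at $\zeta$, the $(i,j)$ coefficients of $\bar\partial Q=\sum\bar\partial\chi_a\wedge Q_a$ and of $\delta(\zeta)\nabla_z\bar\partial Q$ are $O(1/(R_iR_j))$. Hence $|(\bar\partial Q)^{n-k}|\lesssim\prod_{j>k}R_j(\zeta)^{-2}$. Define
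$$\omega_\zeta(t)=t^{2r}\prod_{j>r}\min(t,R_j(\zeta))^2 .$$
Since $\omega_\zeta(t)\le t^{2k}\prod_{j>k}R_j(\zeta)^2$ for $k\ge r$, we obtain
$$|K^r|\lesssim D^{-N}\frac t{\omega_\zeta(t)},\qquad|\nabla_zK^r|\lesssim\Big(\frac1t+\frac1{\delta(\zeta)}\Big)D^{-N}\frac t{\omega_\zeta(t)}. \tag{3.3}$$

If $z$ stays in a compact set and $\zeta$ is near $\partial\Omega$, then (3.1) and (3.3) give $|K|\lesssim\delta(\zeta)^{N-2n}$. Let $f$ be closed, with $\int|f|\delta^{N-2n-1}<\infty$. By mollification, (3.2) applies to $\chi^\varepsilon f$, where $\chi^\varepsilon$ is a cutoff equal to $1$ on $\{\delta>2\varepsilon\}$ with gradient $O(1/\varepsilon)$. Letting $\varepsilon\to0$ gives $\bar\partial Tf=f$. This covers all closed $f\in L^p(\delta^\gamma)$ once $N$ is large.

From now on, $N$ is large in terms of $n$, the exponents and, when it is finite, the type.

### 3.3. Integral estimates

Fix $0\le\theta<\frac1{2n}$ and let $\sigma=1/(1-\theta)$. With $R_j$ and $V_r$ evaluated at $\zeta$, put
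$$F_\zeta(t)=\frac1{V_r}\Big(\frac t{R_r}\,\frac{V_r}{\omega_\zeta(t)}\Big)^\sigma,\qquad\Pi_\zeta(t)=\prod_{j=1}^n\min(t,R_j)^2,$$
$$H(z,\zeta)=D^{-N\sigma}F_\zeta(|z-\zeta|),\qquad\kappa=\frac{\delta(z)}{\delta(\zeta)} .$$
The first estimate in (3.3) becomes
$$|K^r|\lesssim R_r(\zeta)V_r(\zeta)^{-\theta}H^{1/\sigma}. \tag{3.4}$$

Let $x=t/R_r$. If $x\le1$, then $\Pi_\zeta=\omega_\zeta\ge x^{2n}V_r$, so $F_\zeta\Pi_\zeta\le x^{\sigma(1-2n\theta)}$. If $x\ge1$, then $\omega_\zeta=x^{2r}V_r$ and $\Pi_\zeta\le x^{2r-2}V_r$, so $F_\zeta\Pi_\zeta\le x^{-1}$. Therefore
$$\sum_{t\in2^{\mathbb Z}}F_\zeta(t)\Pi_\zeta(t)\lesssim1. \tag{3.5}$$
Note also that $F_\zeta(t)\simeq F_\zeta(t')$ when $t\simeq t'$.

**Lemma 3.2.** *Suppose that $b\ge0$, or that $b>-1$ and $\partial\Omega$ is smooth. For $L\ge1$ and $0<t\le\infty$,*
$$\int_{\{z\in\Omega:\ D\le L,\ |z-\zeta|\le t\}}\kappa^b\,dz\lesssim L^{2n+|b|}\,\Pi_\zeta(t). \tag{3.6}$$
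*Consequently $\int_\Omega H\kappa^b\,dz\lesssim1$, uniformly in $\zeta$.*

*Proof.* The domain of integration lies in a polydisc of radii $CL\min(t,R_j)$. This proves (3.6) when $b\ge0$, since $\kappa\le D$. It also proves it when $t\le\delta(\zeta)/2$, since then $\kappa\simeq1$.

In the remaining case, cover the polydisc by $O(L^{2n}\Pi_\zeta(t)\delta(\zeta)^{-2n})$ balls of radius $\delta(\zeta)$. As $\partial\Omega$ is smooth and $-1<b<0$, each ball contributes $O(\delta(\zeta)^{2n})$.

For the last assertion, decompose dyadically in $D$ and $|z-\zeta|$, and use (3.5). ∎

**Lemma 3.3.** *If $\Omega$ is smooth and of finite type $m$, then $\delta^{1/2}\lesssim R_r\lesssim\delta^{1/m_r}$ for $r\le n-1$. Moreover, for all $x,\zeta\in\Omega$,*
$$|v|_x\lesssim D(x,\zeta)^m\,\frac{\delta(\zeta)}{\delta(x)}\,|v|_\zeta. \tag{3.7}$$

*Proof.* Let $\rho$ be a smooth defining function on $\mathbb C^n$ with bounded derivatives, and let $\eta=\delta(\zeta)$. By (3.1), $|\rho(\zeta+w)|\lesssim\eta$ for $|w|_\zeta\le1$.

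The lower bound for $R_r$ follows from the interior ball condition. For the upper bound we may take $\zeta$ near $\partial\Omega$. By compactness, the restriction of $\rho$ to any $r$-dimensional affine subspace through $\zeta$ has a Taylor coefficient of size $\gtrsim1$ in some degree between $1$ and $m_r$. So the supremum of $|\rho|$ on the ball of radius $t$ in that subspace is $\gtrsim t^{m_r}$ for small $t$. If this ball lies in $\Omega$, then $t^{m_r}\lesssim\eta$.

In particular $|w|\lesssim\eta^{1/m}|w|_\zeta$. Let $P$ be the Taylor polynomial of degree $m-1$ of $w\mapsto\rho(\zeta+w)$. The remainder is $O(|w|^m)$, so $|P|\lesssim\eta$ on $\{|w|_\zeta\le1\}$. Thus the coefficients of $P$ in the rescaled adapted coordinates $w_j/R_j$ are $O(\eta)$. The differential of the remainder is $O(|w|^{m-1})$. Together these give
$$|d\rho(\zeta+w)\,v|\lesssim\eta\,(1+|w|_\zeta)^{m-1}|v|_\zeta .$$
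For $|v|_\zeta=1$ and $|\lambda|\le1$, it follows that $|\rho(x+\lambda v)-\rho(x)|\lesssim\eta D(x,\zeta)^m|\lambda|$. Hence $x+\lambda v\in\Omega$ whenever $|\lambda|<c\,\delta(x)/(\eta D(x,\zeta)^m)$, a radius which is at most $1$ by (3.1). This is (3.7). ∎

**Lemma 3.4.** *If $\Omega$ is smooth and of finite type and $b>0$, then $\int_\Omega H\kappa^b\,d\zeta\lesssim1$, uniformly in $z$.*

*Proof.* Fix $z$ and a nonempty layer $\Sigma=\{\zeta:\eta\le\delta(\zeta)<2\eta\}$ with $\eta\in2^{\mathbb Z}$. Choose $x\in\Omega$ with $|x-z|\lesssim\eta$ and $\delta(x)\gtrsim\eta$. For $\zeta\in\Sigma$ we have $D(x,\zeta)\simeq D(z,\zeta)=D$. By (3.1) and (3.7),
$$D^{-1}|v|_\zeta\lesssim|v|_x\lesssim D^m|v|_\zeta .$$
The radii $R_j(\zeta)$ and $R_j(x)$ are therefore comparable up to a factor $D^m$. Hence $F_\zeta\lesssim D^CF_x$, with $C=C(n,m)$.

We also get $|z-\zeta|_x\lesssim D^{m+1}$. So the set $\{\zeta\in\Sigma:D\le L,\ |z-\zeta|\le t\}$ has volume $\lesssim L^{2n(m+1)}\Pi_x(t)$. A dyadic decomposition and (3.5), applied at $x$, give
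$$\int_\Sigma H\,D^{b+1}d\zeta\lesssim1 .$$
Since $\kappa\le D$, we have $\kappa^b\le D^{b+1}\min(\kappa^b,\kappa^{-1})$. On $\Sigma$ we have $\kappa\simeq\delta(z)/\eta$, so the sum over $\eta$ is bounded. ∎

### 3.4. Sufficiency of (2.1) and (2.2)

*Proof of sufficiency in (1).* Put $g=|f|\delta^{\gamma/p}$. By (2.1) and (3.4),
$$\delta(z)^{\gamma'/q}|Tf(z)|\lesssim\int_\Omega\kappa^{\gamma'/q}H^{1/\sigma}g\,d\zeta .$$
If $p=1$, then $\sigma=q$, and Minkowski's inequality and Lemma 3.2 finish the proof.

If $p>1$, choose $\varepsilon>0$ such that $b=\gamma'-\varepsilon q/p'>-1$. Since $1/\sigma=1/q+1/p'$, Hölder's inequality with exponents $q$, $p'$, $1/\theta$ bounds the right side by
$$\Big(\int H\kappa^bg^p\,d\zeta\Big)^{1/q}\Big(\int H\kappa^\varepsilon\,d\zeta\Big)^{1/p'}\|g\|_p^{p\theta}.$$
The middle factor is bounded by Lemma 3.4. Raise to the power $q$ and integrate in $z$. Lemma 3.2 gives the bound $\|g\|_p^{p+pq\theta}=\|g\|_p^q$. ∎

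*Proof of sufficiency in (2).* Take $\theta=1/p$, so that $\sigma=p'$. We claim that
$$|Tf(z)-Tf(z')|\lesssim h^\alpha\|f\|_{L^p(\delta^\gamma)}\qquad\text{if }h=|z-z'|\le\delta(z)/4. \tag{3.8}$$
It suffices to bound the $L^{p'}$ norm of $(K^r(z,\cdot)-K^r(z',\cdot))\,\delta^{-\gamma/p}$ by $Ch^\alpha$.

First consider the region $|\zeta-z|\ge\delta(z)/2$. For $x$ in the segment $[z,z']$ we have $\delta(\zeta)\lesssim|\zeta-x|$. So (3.3) and (2.2) give
$$|\nabla_xK^r(x,\zeta)|\,\delta(\zeta)^{-\gamma/p}\lesssim\delta(\zeta)^{\alpha-1}H(x,\zeta)^{1/p'} .$$
By Lemma 3.4 with $b=(1-\alpha)p'$, this region contributes $O(h\,\delta(z)^{\alpha-1})=O(h^\alpha)$.

In the region $|\zeta-z|<\delta(z)/2$ we have $\delta(\zeta)\simeq\delta(z)$, $|K^r|\lesssim t^{1-2n}$ and $|\nabla K^r|\lesssim t^{-2n}$. Splitting at $t=2h$ bounds the unweighted norm by $Ch^{1-2n/p}$ if $p<\infty$, and by $Ch\log(\delta(z)/h)$ if $p=\infty$. In both cases the contribution is $O(h^\alpha\delta(z)^{1-2n/p-\alpha-\gamma/p})$. This is $O(h^\alpha)$, because
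$$\delta^{1-2n/p}\le R_r^{1-2n/p}\le R_rV_r^{-1/p}\lesssim\delta^{\alpha+\gamma/p}.$$

Thus (3.8) holds. The value of $Tf$ at a fixed point is also $O(\|f\|)$. If $\alpha>0$, the usual Hardy–Littlewood chaining along inward normals gives $Tf\in\Lambda_\alpha$. If $\alpha=0$, chaining along the radii of a ball $B(x,t)\subset\Omega$ gives
$$|Tf(z)-Tf(x)|\lesssim\Big(1+\log\frac t{t-|z-x|}\Big)\|f\| .$$
The right side has mean $O(\|f\|)$ on the ball, so $Tf\in BMO$. ∎

### 3.5. Necessity of (2.1) and (2.2)

We localize the classical test forms (see [CKM], and [Sa] for an $L^2$ version) at the scale $R_r$. The argument does not use finite type, and it uses smoothness only when $\gamma<0$.

Fix $a\in\Omega$ and take adapted coordinates centered at $a$. Evaluate $R_j$, $V_r$ and $\delta$ at $a$. Let $t_j=c\min(R_j,R_r)$, with $c$ so small that the polydisc $P=\{|z_j|<t_j\}$ lies in $E_a(3)$. Its volume is comparable to $V_r$.

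Let $\chi\ge0$ be a smooth radial function with compact support in the unit disc, equal to $1$ on the disc of radius $\frac12$. Set
$$f=\frac{z_n}{t_n}\,G_a^N\prod_{j\le r}\chi(2z_j/t_j)\ d\bar z_1\wedge\dots\wedge d\bar z_r,$$
$$\varphi=\frac{\bar z_n}{t_n}\prod_{j\le n}\chi(z_j/t_j)\ dz_1\wedge\dots\wedge dz_n\wedge d\bar z_{r+1}\wedge\dots\wedge d\bar z_n .$$
The form $f$ is closed, and $|f|\lesssim D(z,a)^{1-N}$. On its support, $D(z,a)\le L$ implies $|z|\lesssim LR_r$. So (3.6) gives
$$\|f\|_{L^p(\delta^\gamma)}\lesssim V_r^{1/p}\delta^{\gamma/p}.$$

By the mean value property and $G_a(a)=1$, we have $|\int f\wedge\varphi|\simeq V_r$. Only derivatives in $\bar z_1,\dots,\bar z_r$ occur in $\bar\partial\varphi$. Hence $|\bar\partial\varphi|\lesssim1/R_r$, and the coefficients of $\bar\partial\varphi$ are odd in $z_n$. Write $z^*=(z_1,\dots,z_{n-1},-z_n)$. If $\bar\partial u=f$, Stokes' formula gives, coefficientwise,
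$$R_rV_r\lesssim\int_P|u(z)-u(z^*)|\,dz. \tag{3.9}$$

The right side of (3.9) is at most $CV_r^{1-1/q}\delta^{-\gamma'/q}\|u\|_{L^q(\delta^{\gamma'})}$. It is also at most $CV_r\delta^\alpha\|u\|_{\Lambda_\alpha}$. For $\alpha>0$ this holds because $|z-z^*|\lesssim\delta$. For $\alpha=0$, cover $P$ by $O(V_r\delta^{-2n})$ balls of radius $2t_n$ centered on $P\cap\{z_n=0\}$; these lie in $\Omega$ and are invariant under $z\mapsto z^*$.

Choosing $u$ with $\|u\|\le C\|f\|$ gives (2.1) and (2.2) respectively. Theorem 2.1 is proved. ∎

*Proof of the corollary.* Lemma 3.3 gives $V_r\gtrsim R_r^{2r}\delta^{n-r+1}$. Hence $R_rV_r^{-\theta}\lesssim\delta^{(1-\nu\theta)/m_r}$ for $0\le\theta<\frac1{2n}$. Insert this in (2.1), and in (2.2) with $\theta=1/p$. The restrictions on $\theta$ and $\alpha$ in Theorem 2.1 hold because $\nu+m_r\gamma\ge\nu+m_r\gamma'>2n$. ∎

## 4. Proof of Theorem 2.2

Necessity was proved in Section 3.5. For $p=1$, the proof in Section 3.4 uses only Lemma 3.2 with $b=\gamma'\ge0$, so it applies to every $\Omega$.

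It remains to treat $r=1$ and $q\le2$. Write $V=V_1$. We pass from $L^2$ to $L^q$ by means of a plurisubharmonic weight depending on the data. A related device appears in the $L^{2/m}$ extension theorem of [BP].

We use the Donnelly–Fefferman estimate [DoF] in the following form (see [BC], [Bl]). *Let $\Omega$ be pseudoconvex and $\varphi$ plurisubharmonic. Let $\psi$ be smooth and strictly plurisubharmonic, with $i\partial\psi\wedge\bar\partial\psi\le i\partial\bar\partial\psi$. Then each closed $(0,1)$-form $g$ for which the right side below is finite has a solution $u$ with*
$$\int|u|^2e^{-\varphi}\le C\int|g|^2_{i\partial\bar\partial\psi}\,e^{-\varphi}.$$

Let $\mathcal K$ be the Bergman kernel on the diagonal. We need
$$|\partial\log\mathcal K(v)|^2\lesssim|v|_a^2\lesssim\partial\bar\partial\log\mathcal K(v,\bar v)\qquad\text{at each }a\in\Omega. \tag{4.1}$$
These bounds are known [NPZ], [Z], and they follow quickly from Lemma 3.1. The mean value inequality gives $\mathcal K\lesssim1/V(a)$ on $E_a(3)$. By (3.6), $\|G_a^N\|_2^2\lesssim V(a)$, so $\mathcal K(a)\simeq1/V(a)$. Cauchy's estimate for the Bergman kernel then gives the first inequality. Testing the extremal formula for the Bergman metric on the functions $(\ell_j-1)G_a^N$ gives the second.

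So $\psi=c\log\mathcal K$ is admissible for small $c$. With $|g|_*(z)=\sup_{|v|_z\le1}|g(z)(\bar v)|$, we obtain solutions satisfying
$$\int|u|^2e^{-\varphi}\lesssim\int|g|_*^2\,e^{-\varphi}. \tag{4.2}$$

**Local solutions.** Let $f\in L^p(\delta^\gamma)$ be closed and nonzero. For $a\in\mathcal A$ put
$$c_a=R_1(a)V(a)^{-1/p}\|f\|_{L^p(E_a(3))} .$$
By (2.1), bounded overlap and $q\ge p$,
$$S:=\sum_ac_a^qV(a)\delta(a)^{\gamma'}\lesssim\|f\|_{L^p(\delta^\gamma)}^q .$$

The map $(\ell_1,\dots,\ell_n)$ sends $E_a(3)$ onto a ball of fixed radius. In these coordinates the coefficients of $f$ are $O(R_1(a)|f|)$. Apply the operator $T$ of that ball. For $z$ in a smaller ball, its kernel is $O(|z-\zeta|^{1-2n})$. Since $\theta<\frac1{2n}$, Young's inequality gives a solution $u_a$ with
$$\|u_a\|_{L^q(E_a(2))}\lesssim c_aV(a)^{1/q}.$$
The function $u'=\sum\chi_au_a$ therefore satisfies $\int|u'|^q\delta^{\gamma'}\lesssim S$.

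Let $g=f-\bar\partial u'$. On $E_b(1)$, $b\in\mathcal A$, we have $g=-\sum_a(u_a-u_b)\bar\partial\chi_a$. If $z\in E_a(1)\cap E_b(1)$, then $E_a(2)\cap E_b(2)$ contains a set $\{\xi:|\xi-z|_z<c\}$, on which $u_a-u_b$ is holomorphic. The mean value inequality gives $|u_a-u_b|(z)\lesssim c_a+c_b$. Hence
$$|g|_*(z)\lesssim\max\{c_a:z\in E_a(1)\}. \tag{4.3}$$

**Global correction.** Set
$$\Psi=\sum_{a\in\mathcal A}c_a^q\,|G_a|^N .$$
By (3.6), $\int\Psi\delta^{\gamma'}\lesssim S$. The terms are nonnegative and subharmonic, so the series converges locally uniformly. Each term has a plurisubharmonic logarithm, and hence so does $\Psi$. By (4.3) and Lemma 3.1, $|g|_*\lesssim\Psi^{1/q}$.

Since $\Omega$ is pseudoconvex, $q\le2$ and $\gamma'\ge0$, the function
$$\varphi=\tfrac{2-q}q\log\Psi-\gamma'\log\delta$$
is plurisubharmonic. By (4.2), there is $u''$ with $\bar\partial u''=g$ and
$$\int|u''|^2e^{-\varphi}\lesssim\int\Psi^{2/q}\,\Psi^{-(2-q)/q}\,\delta^{\gamma'}\lesssim S .$$
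Hölder's inequality now gives
$$\int|u''|^q\delta^{\gamma'}\le\Big(\int|u''|^2e^{-\varphi}\Big)^{q/2}\Big(\int\Psi\delta^{\gamma'}\Big)^{1-q/2}\lesssim S .$$
Thus $u'+u''$ is the required solution. ∎

## 5. Proof of Theorem 2.3

Following Sibony's strategy [Si], we cut off a holomorphic function and show that no holomorphic correction makes it small. Our domain imitates, at a sequence of scales, the tube over a light cone. The use of many frequencies near that cone is suggested by the counterexamples for Bergman projections in [BBGR].

### 5.1. The domain

Write $z=(z',w)$ with $z'=x+iy\in\mathbb C^{n-1}$. Let $\Phi$ be a smooth convex function on $[0,\infty)$ vanishing exactly on $[0,1]$, with $\Phi'\le1$ and $\Phi(t)\ge t-2$. Put $\lambda_0=10$, $\lambda_k=e^{\lambda_{k-1}}$, $b_k=1/\lambda_{k-1}$, and
$$\phi_k(z)=\lambda_k^{-1}\Phi(\lambda_k|y|)+\Phi(|z|/b_k)^2,\qquad\rho=-\operatorname{Re}w+\sum_{k\ge1}\varepsilon_k\phi_k .$$
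Choose $\varepsilon_k>0$ decreasing so fast that the series converges in $C^\infty_{\rm loc}$, and that
$$\sum_k\varepsilon_kb_k^{-2}\le\tfrac14,\qquad\sum_{j>k}\varepsilon_j\phi_j\le\varepsilon_k/\lambda_k\ \text{ on }\{|z|\le1\}.$$

The function $\rho$ is convex and tends to $+\infty$ at infinity. Its Hessian is positive definite away from $0$. Also $\rho(0)=0$ and $d\rho(0)\ne0$. So $\Omega=\{\rho<0\}$ is smoothly bounded and convex, and strongly convex except at $0$. On $\Omega$ we have $\delta\simeq-\rho$ and $\operatorname{Re}w>0$. Moreover,
$$\partial\rho/\partial\operatorname{Re}w\le-\tfrac12\qquad\text{for }0\le\operatorname{Re}w\le1. \tag{5.1}$$

Fix a large $k$ and drop it from the notation, so that $b=1/\log\lambda$. All constants below are independent of $k$. Put $W=w/\varepsilon$ and $t=\operatorname{Re}W-|y|$. The functions $\phi_j$ with $j<k$ vanish on $\{|z|\le b\}$. Therefore
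$$-\rho/\varepsilon\le t+2/\lambda\ \text{ everywhere},\qquad-\rho/\varepsilon\ge t-1/\lambda\ \text{ on }\{|z|\le b\}. \tag{5.2}$$

### 5.2. The data

Fix $p>4(n-1)/(n-2)$ and $\gamma>-1$. We allow $p=\infty$, with $\gamma=0$. Let $\mu=\lambda^\beta$, where $\beta>0$ is so small that
$$(1-\beta)\frac{n-2}4>\beta+\frac{n-1}p. \tag{5.3}$$
Let $\Xi$ be a maximal $\sqrt{\mu/\lambda}$-separated subset of the unit sphere of $\mathbb R^{n-1}$. It has $M\simeq(\lambda/\mu)^{(n-2)/2}$ elements. Define
$$h_\xi=\exp\big(-\lambda W-i(\lambda+\mu)\,\xi\cdot z'\big),\qquad h=\sum_{\xi\in\Xi}h_\xi,\qquad f=\frac{h\ \bar\partial[\chi(\mu y)]}{(1+W)^2}.$$
Here $\chi$ is smooth, equal to $1$ on $\{|y|\le1\}$ and supported in $\{|y|\le2\}$. The form $f$ is closed and smooth on $\overline\Omega$.

On the support of $f$ we have $1/\mu\le|y|\le2/\mu$. Hence
$$|h_\xi|=e^{-\lambda\operatorname{Re}W+(\lambda+\mu)\xi\cdot y}\le e^2\,e^{-\lambda t}\exp\Big(-\frac\lambda{2\mu}\Big|\xi-\frac y{|y|}\Big|^2\Big).$$
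By the separation of $\Xi$, the last factors have a bounded sum. With (5.2), this gives
$$|f|\lesssim\mu\,e^{-\lambda t}|1+W|^{-2}\lesssim\mu\,e^{\lambda\rho/\varepsilon}|1+W|^{-2}.$$

Let $p<\infty$. On $\{\operatorname{Re}w\le1\}$, (5.1) allows us to use $-\rho$ in place of $\operatorname{Re}w$ as a variable of integration. That integral contributes $(\varepsilon/\lambda)^{1+\gamma}$, and the integral in $\operatorname{Im}w$ contributes $\varepsilon$. On $\{\operatorname{Re}w\ge1\}$ we have $|f|\lesssim\mu e^{-\lambda/(2\varepsilon)}$, which is negligible. Thus, for $p=\infty$ as well,
$$\|f\|_{L^p(\delta^\gamma)}\lesssim\mu\,\big(\varepsilon^{2+\gamma}\lambda^{-1-\gamma}\big)^{1/p}. \tag{5.4}$$

### 5.3. Lower bound for the solutions

Suppose that the corresponding assertion of the theorem is false. Apply the open mapping theorem, using closed forms continuous on $\overline\Omega$ when $p=\infty$. It gives a solution of $\bar\partial u=f$ that also satisfies the bound (5.4). Put
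$$v=(1+W)^2u,\qquad g=\chi(\mu y)h-v .$$
Then $g$ is holomorphic on $\Omega$.

From now on we use the coordinates $(z',W)$ and their Lebesgue measure. By (5.2), the set
$$U=\{|z'|\le b/2,\ |W|\le b/2,\ t\ge2/\lambda\}$$
lies in $\Omega$, and $\delta\simeq\varepsilon t$ on it. The powers of $\varepsilon$ cancel in (5.4), leaving
$$\|v\|_{L^p(U,\,t^\gamma)}\lesssim\mu\,\lambda^{-(1+\gamma)/p}. \tag{5.5}$$
On $U$ we also have $|\chi(\mu y)h|\lesssim M$. The mean value inequality on balls of radius $c/\lambda$ therefore gives a constant $A$ such that
$$|g|\le\lambda^A\quad\text{on }U'=\{|z'|\le b/3,\ |W|\le b/3,\ t\ge3/\lambda\}.$$

Fix $y$ and $\operatorname{Re}W$ with $|y|\le1/\lambda$ and $4/\lambda\le\operatorname{Re}W\le5/\lambda$. Let $S$ be the corresponding slice, parametrized by $(x,\operatorname{Im}W)\in\mathbb R^n$. On $S$ we have $\chi(\mu y)=1$, and each $|h_\xi|$ is a constant comparable to $1$. Let $\psi=\psi_0((x,\operatorname{Im}W)/b)$, where $\psi_0\ge0$ is a fixed nonzero test function supported in the ball of radius $1/20$.

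**Lemma 5.1.** *For every $J$, uniformly in $S$ and in $\xi\ne\xi'\in\Xi$,*
$$\int_Sh_\xi\overline{h_{\xi'}}\,\psi=O(\lambda^{-J}),\qquad\int_Sg\,\overline{h_\xi}\,\psi=O(\lambda^{-J}).$$

*Proof.* The first integrand oscillates in $x$ with frequency at least $\sqrt{\lambda\mu}$. Integration by parts gives the first estimate.

For the second, $\overline{h_\xi}$ is a bounded constant multiple of $1/h_\xi$ on $S$. Through a point $(z',W)$ of $\operatorname{supp}\psi\subset S$, consider the complex line
$$\zeta=s+i\tau\longmapsto(z'+i\zeta\xi,\ W+\zeta).$$
Its imaginary axis stays in $S$, and $t$ does not decrease as $s$ increases from $0$. Hence the rectangle $0\le s\le b/10$, $|\tau|\le b/10$ is mapped into $U'$. Along the line, $1/h_\xi$ is a constant multiple of $e^{-\mu\zeta}$. By Fubini's theorem it suffices to estimate
$$I=\int g(i\tau)\,e^{-i\mu\tau}\psi(\tau)\,d\tau,$$
where $g$ and $\psi$ now denote the restrictions to the line. Note that $\psi(\tau)$ is supported in $|\tau|<b/10$.

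Let $\chi_1$ be a cutoff equal to $1$ near $0$ and supported in $(-\frac1{10},\frac1{10})$. For an integer $L$, put
$$\tilde\psi(s+i\tau)=\chi_1(s/b)\sum_{j\le L}\psi^{(j)}(\tau)\frac{(-is)^j}{j!}.$$
Then $|\bar\partial\tilde\psi|\lesssim s^Lb^{-L-1}$. Stokes' formula on the rectangle gives
$$|I|\lesssim\lambda^Ab^{-L}\int_0^\infty s^Le^{-\mu s}ds\lesssim\lambda^A(\mu b)^{-L}.$$
Since $\mu b=\lambda^\beta/\log\lambda$ and $L$ is arbitrary, the lemma follows. ∎

On $S$ we have $v=h-g$. The lemma therefore gives
$$\Big|\int_Sv\,\bar h\,\psi\Big|\simeq\int_S|h|^2\psi\simeq Mb^n .$$
By the Cauchy–Schwarz inequality, $\int_S|v|^2\psi\gtrsim Mb^n$. Since $p\ge2$, Hölder's inequality gives $\|v\|_{L^p(S\cap U)}\gtrsim M^{1/2}b^{n/p}$.

The parameters $(y,\operatorname{Re}W)$ of the slices fill a set of measure comparable to $\lambda^{-n}$, on which $t\simeq1/\lambda$. Hence
$$\|v\|_{L^p(U,\,t^\gamma)}\gtrsim M^{1/2}\big(b^n\lambda^{-n-\gamma}\big)^{1/p}.$$
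Comparing with (5.5), we find
$$\lambda^{(1-\beta)(n-2)/4}\lesssim\lambda^{\beta+(n-1)/p}(\log\lambda)^{n/p}.$$
As $k\to\infty$, this contradicts (5.3). Theorem 2.3 is proved. ∎

**Remark.**

1. For $(0,1)$-forms on general convex domains with $n\ge3$, the range $2<p\le4(n-1)/(n-2)$ is not decided here. Nor is the sufficiency of (2.1) for $r\ge2$ and $p>1$ without finite type.
2. The construction of Section 5 needs $n\ge3$. It says nothing about sup-norm estimates on convex domains of $\mathbb C^2$ [BFGK, Problem 6.4.1].
3. We have not considered the higher-order Sobolev estimates of [Y] and [CD2].
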